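# Exotic tori admit no smooth action of $\mathrm{SL}_d(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homotopy torus of dimension $d\ne4$ with a nontrivial $C^\infty$ action of $\mathrm{SL}_d(\mathbb Z)$ is diffeomorphic to the standard torus. For $d\ge7$ we classify all such actions. In particular, the volume-preserving ones are smoothly conjugate to linear actions.

## 1. Introduction

Smooth means $C^\infty$. A *homotopy $d$-torus* is a closed smooth manifold $M$ homotopy equivalent to $T^d=\mathbb R^d/\mathbb Z^d$. Bustamante, Krannich, Kupers and Tshishiku [BKKT], following [BT1], ask:

- **(A)** Does $\mathrm{SL}_d(\mathbb Z)$ act smoothly and nontrivially on $M$?
- **(S)** Is $\mathrm{Diff}^+(M)\to\mathrm{SL}_d(\mathbb Z)$ split surjective?

### Previous results

For $d\neq4$, Theorem A of [BKKT] says that a splitting exists *up to isotopy* exactly when $M\cong T^d\sharp\Sigma$ for a homotopy sphere $\Sigma\in\Theta_d$ with $\eta\cdot\Sigma$ divisible by $2$. Their Corollary C answers (A) and (S) negatively for all other $M$. The paper [BT2] refines this obstruction to subgroups $\mathbb Z^2$. These results leave both questions open for infinitely many exotic tori, including $T^d\sharp\Sigma$ whenever $d=7$ or $\Sigma$ has odd order.

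Fisher and Melnick [FM, Conjecture 3.6] conjectured a classification of actions of lattices in $\mathrm{SL}_d(\mathbb R)$ on closed $d$-manifolds. Rodriguez Hertz and Wang [RW] recently obtained the classification for *real-analytic* actions.

For smooth actions, the known conjugacy theorems need dynamical hypotheses. For example, [BRW1] gives a smooth conjugacy when there is an Anosov element, and [BL] gives a measurable conjugacy when there is positive entropy. Brown, Rodriguez Hertz and Wang [BRW2, §1] ask whether every volume-preserving action of such a lattice on $T^d$ with infinite image is smoothly conjugate to an affine action.

### New results

**Theorem 1.** *Let $M$ be a homotopy torus of dimension $d\ge2$, $d\ne4$. The following are equivalent:*

1. *$\mathrm{SL}_d(\mathbb Z)$ acts smoothly and nontrivially on $M$;*
2. *$\mathrm{Diff}^+(M)\to \mathrm{SL}_d(\mathbb Z)$ is split surjective;*
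3. *$M$ is diffeomorphic to $T^d$.*

This follows from a classification. The models are obtained by inserting discs as in [FM].

Let $\theta$ be the flow of a smooth vector field on $(0,\infty)$ that equals $r\partial_r$ near $0$ and near $\infty$ and has a zero. Let $\mathbb R^d_\theta$ be $\mathbb R^d$ with the smooth $\mathrm{GL}_d(\mathbb R)$-action
$$g*(ru)=\theta_{\log|gu|}(r)\,\frac{gu}{|gu|}\quad(|u|=1),\qquad g*0=0 .$$
Each $g$ acts linearly near $0$ and near $\infty$. The *core* of $\mathbb R^d_\theta$ is the closed ball whose radius is the largest zero of the vector field. There is a unique equivariant diffeomorphism $j$ from the linear $\mathbb R^d\setminus0$ to the complement of the core that is the identity near $\infty$. It is radial.

Choose finitely many positive integers and such a flow for each. Let $P\subset T^d$ be the set of points whose order is one of these integers. Replace each $x\in P$ by the corresponding core, identifying $x+v$ with $j(v)$ for small $v\ne0$. An element $\gamma\in \mathrm{SL}_d(\mathbb Z)$ acts linearly on $T^d\setminus P$, and maps the core at $x$ to the core at $\gamma x$ by $\gamma*$. We call the resulting $\mathrm{SL}_d(\mathbb Z)$-manifold a *model*. Since $j$ is radial, every model is diffeomorphic to $T^d$.

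**Theorem 2.** *Let $d\ge7$. Up to an automorphism of $\mathrm{SL}_d(\mathbb Z)$, every nontrivial smooth action of $\mathrm{SL}_d(\mathbb Z)$ on a homotopy $d$-torus is smoothly conjugate to a model.*

**Corollary 3.** *If such an action preserves a volume form or has a dense orbit, it is smoothly conjugate to the linear action, up to an automorphism.*

Thus, for $\mathrm{SL}_d(\mathbb Z)$ with $d\ge7$, we prove the smooth Fisher–Melnick conjecture on homotopy tori and answer the question of [BRW2]. The proof uses torsion and infinite differentiability. We make no claim about $d=4$, finite-index subgroups, or $C^r$ actions with $r<\infty$.

**Outline.** Smith theory gives a $3$-manifold $Q\subset M$ fixed by $\mathrm{SL}_{d-3}(\mathbb Z)$ (§3). The Taylor series of unipotent elements along $Q$ give three commuting vector fields (§4). We prove that they are everywhere independent (§5), and deduce that $Q$ is a $3$-dimensional model (§6). We then extend the conjugacy from $Q$ to $M$ (§7). Smith theory has been applied to these groups before, for instance in [BV]. The formal linearisation in §4 follows Cairns and Ghys [CG].

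## 2. Notation and quoted results

In §§3–7 we assume that $d\ge7$ and that $\Gamma=\mathrm{SL}_d(\mathbb Z)$ acts smoothly on a homotopy $d$-torus $M$, inducing the standard action on $\pi_1M=\mathbb Z^d$.

The elementary matrix $E_{ij}$ sends $x_i$ to $x_i+x_j$. We regard $\mathbb R^k\subset\mathbb R^d$ and $T^k\subset T^d$ using the first $k$ coordinates. We use these subgroups of $\Gamma$:

- $H_k$, the pointwise stabiliser of $\mathbb R^k$;
- $\Lambda_k\cong \mathrm{SL}_{d-k}(\mathbb Z)$, acting on the last $d-k$ coordinates;
- $D_k$, the diagonal matrices in $\Lambda_k$;
- $\Gamma_3\cong\mathrm{SL}_3(\mathbb Z)$, acting on coordinates $1,2,3$;
- $\Gamma_{23}\cong\mathrm{SL}_2(\mathbb Z)$, acting on coordinates $2,3$.

Positive constants $c,C$ may change from line to line. They do not depend on an order of vanishing $N$ unless written $C_N$.

We quote the following results.

**(F1)** [Br, Ch. III] The fixed set of a smooth action of a finite $2$-group on a mod $2$ acyclic manifold is a mod $2$ acyclic submanifold. In particular it is nonempty and connected.

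**(F2)** [BMS, §16] Let $\Delta$ have finite index in $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$. Every finite-dimensional real representation $R$ of $\Delta$ agrees with an algebraic representation on a finite-index subgroup, and $H^1(\Delta;R)=0$.

**(F3)** [LMR] The word length of $\gamma\in\Gamma$ is at most $C\log(2\|\gamma\|)$. So, by the chain rule, in a smooth action on a closed manifold each $C^k$ norm of $\gamma^{\pm1}$ is bounded by a polynomial in $\|\gamma\|$.

**(F4)** [BRW1, Theorem 1.3] Suppose that $\Gamma$ acts on $T^d$ by homeomorphisms, standardly on $\pi_1$, and that the action lifts to $\mathbb R^d$. Then some continuous map homotopic to the identity semiconjugates a finite-index subgroup to its linear action. This applies to $M$, which is homeomorphic to $T^d$ [HW].

**(F5)** [Th] If $\Delta$ is finitely generated and $H^1(\Delta;\mathbb R)=0$, then every homomorphism from $\Delta$ to the germs of increasing $C^1$ diffeomorphisms of $(\mathbb R,0)$ is trivial.

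We also need two elementary facts.

First, *for $n\ge4$, a nontrivial $n$-dimensional representation of $\mathrm{SL}_n(\mathbb Z)$ is the standard one or its dual.* If the algebraic representation in (F2) is nontrivial, this follows from Schur's lemma and perfectness. Otherwise the image is finite. The abelian group $\langle E_{1j}:j>1\rangle$ then has a nontrivial weight, whose $\mathrm{SL}_{n-1}(\mathbb Z)$-orbit has at least $2^{n-1}-1>n$ elements. This is impossible.

Second, *finite-index subgroups of $\mathrm{SL}_3(\mathbb Z)$ act minimally on $\mathbb{RP}^2$ and on its dual.* Indeed, powers of transvections move any point arbitrarily close to any rational point.

## 3. Fixed submanifolds

**Lemma 3.1.** *The action lifts to the universal cover $\tilde M$, and there is a proper continuous $\Gamma\ltimes\mathbb Z^d$-equivariant map $h:\tilde M\to\mathbb R^d$.*

*Proof.* The obstruction to lifting lies in $H^2(\Gamma;\mathbb Z^d)$. This group vanishes if $H^2(\Gamma;\mathbb R^d)$ and $H^1(\Gamma;T^d)$ do.

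For a set $I$ of at most four indices, let $D^I\subset D_0$ consist of the matrices whose diagonal is constant on $I$. It fixes no nonzero vector. Given an extension of $\Gamma$ by $\mathbb R^d$, lift the finite group $D_0$. Then $E_{ij}$ has a unique lift commuting with $D^{\{i,j\}}$. Each relator in the standard presentation [Mi, Corollary 10.3] involves a set $I$ of at most four indices. Evaluated on our lifts, it is a vector fixed by $D^I$, hence zero. So the extension splits.

Let $c$ be a $1$-cocycle with values in $T^d$. For $l\neq i$ and $k\notin\{i,j,l\}$, the relation $[E_{ij},E_{kl}]=1$ shows that the $l$th coordinate of $c(E_{ij})$ vanishes. Thus $c(E_{ij})=c_{ij}e_i$. The relation $E_{ij}E_{jk}=E_{ik}E_{jk}E_{ij}$ gives $c_{ik}=c_{jk}=:a_k$. So $c$ is the coboundary of $(a_1,\dots,a_d)$.

Now lift the map of (F4) to $\tilde M$. By (F2), after adding a constant it is equivariant for a finite-index subgroup. Average its conjugates over the cosets to obtain $h$. It is proper because it is $\mathbb Z^d$-equivariant. ∎

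**Lemma 3.2.** *For $0\le k\le3$, let $\tilde M_k\subset\tilde M$ be the fixed set of $D_k$.*

1. *$\tilde M_k$ is a mod $2$ acyclic $k$-manifold, and $M_k=\tilde M_k/\mathbb Z^k$ is a closed submanifold of $M$. In particular, $\tilde M_0$ is a point $o$.*
2. *$\Lambda_k$ fixes $\tilde M_k$ pointwise and acts on each normal space by the standard representation.*
3. *$\tilde M_k$ is the fixed set of $H_k$.*

*Proof.* Let $A\subset\Gamma$ be a finite $2$-group with fixed space $\mathbb R^k$. Then $\tilde M^A$ is mod $2$ acyclic and lies in $h^{-1}(\mathbb R^k)$. Hence $\tilde M^A/\mathbb Z^k$ is a closed manifold with the mod $2$ homology of $T^k$, so it has dimension $k$. It embeds in $M$, since a deck translation between two $A$-fixed points is $A$-fixed. This proves (1). It also shows that two nested finite $2$-groups with fixed space $\mathbb R^k$ have the same fixed set in $\tilde M$.

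Take distinct $i,j,l>k$, and let $\delta\in D_k$ negate coordinates $j$ and $l$. The involution $E_{ij}\delta$ commutes with $A=D_k\cap D^{\{i,j\}}$. As $d-k\ge4$, the groups $A$, $D_k$ and $\langle A,E_{ij}\delta\rangle$ all have fixed space $\mathbb R^k$. So $E_{ij}$ fixes $\tilde M_k$ pointwise, and hence so does $\Lambda_k$.

The normal representations of $\Lambda_k$ are nontrivial on $D_k$, so they are standard or dual. By continuity of characters, the type is constant on $\tilde M_k$. It is therefore the type of the $\Gamma$-module $T_o\tilde M$.

Suppose this type is standard. The set of points of $\tilde M_k$ fixed by $H_k$ is closed and contains $o$. We show that it is open. Let $y$ belong to it, and let $i\le k<j$. The matrices $E_{ab}$ with $a,b>k$ and $a\ne j$ commute with $E_{ij}$ and have no common nonzero fixed normal vector. By the implicit function theorem, their common fixed set near $y$ is $\tilde M_k$. Thus $E_{ij}^{-1}y'\in\tilde M_k$ for $y'\in\tilde M_k$ near $y$. For $l>k$ with $l\ne j$, it follows that
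$$E_{il}y'=E_{ij}E_{jl}E_{ij}^{-1}E_{jl}^{-1}y'=y'.$$
This proves openness, and hence (3).

If the type were dual, the same argument after applying inverse transpose would show that $E_{21}$ fixes $\tilde M_1$ pointwise. But $E_{21}$ moves the deck translate $o+e_1\in\tilde M_1$. ∎

Put $Q=M_3$, $\tilde Q=\tilde M_3$ and $V=\mathbb R^3$. The group $\Gamma_3$ acts on $Q$. By Lemma 3.2(1), $H^1(Q;\mathbb F_2)=\mathrm{Hom}(\mathbb Z^3,\mathbb F_2)$. Since $\pi_1Q$ surjects onto $\mathbb Z^3$, it follows that $H^1(Q;\mathbb R)=V^*$ as a $\Gamma_3$-module.

## 4. Three commuting vector fields

**Lemma 4.1.** *For $k=1,3$ there are tubular coordinates $(y,w)\in M_k\times\mathbb R^{d-k}$ in which each $\lambda\in\Lambda_k$ has Taylor series $(y,\lambda w)$ along $M_k$.*

*Proof.* Put $n=d-k$. The normal bundle $\nu$ is $\mathbb R^n\otimes\mathcal N_k$, where $\mathcal N_k=\mathrm{Hom}_{\Lambda_k}(\mathbb R^n,\nu)$ is a line bundle. The class $w_1(\mathcal N_3)$ is $\Gamma_3$-invariant, hence zero. Also $\mathcal N_1\cong\mathcal N_3|_{M_1}$. So both are trivial. The isotypic splitting of $TM|_{M_k}$ now gives coordinates in which the claim holds to first order.

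Suppose the claim holds in degrees below $r$, where $r\ge2$. The terms of degree $r$ define a $1$-cocycle with values in
$$\mathrm{Sym}^r(\mathbb R^n)^*\otimes\big(\mathrm{Vect}(M_k)\oplus\mathbb R^n\otimes C^\infty(M_k)\big).$$
This module is a direct sum of finite-dimensional representations, and $\Lambda_k$ is finitely generated. So the cocycle is a coboundary by (F2), and a coordinate change of degree $r$ removes it. Borel's lemma realises the resulting formal coordinate change by a smooth one. ∎

For $n\ge2$, the symmetric powers of $(\mathbb R^n)^*$ are absolutely irreducible under $\mathrm{SL}_n(\mathbb Z)$. Hence:

**(∗)** *Invariant formal functions of $w\in\mathbb R^n$ are constant, and equivariant formal maps $\mathbb R^n\to\mathbb R^n$ are scalar multiples of the identity.*

Take $k=3$, so that $n=d-3\ge4$ and $w=(w_4,\dots,w_d)$. By (∗), an element $g\in\Gamma_3$ has Taylor series $(gy,a_g(y)w)$. We have $a_g>0$, since $a_g$ is nowhere zero and $a_g(o)=1$.

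Let $U=\mathbb Z^3\otimes(\mathbb Z^n)^*$ be the abelian normal subgroup of $H_3$ generated by the $E_{ij}$ with $i\le3<j$. It acts trivially on each normal space of $Q$. Indeed, $\Lambda_3$ permutes its generalised weight spaces, and finite-index subgroups of $\Lambda_3$ act irreducibly. So there is only one weight, which is $\Lambda_3$-invariant and hence trivial. The $U$-fixed subspace is then nonzero and $\Lambda_3$-invariant, so it is everything.

Thus, for $u\in U$, the operator $u^*-1$ raises the order of vanishing in $C^\infty(Q)[[w]]$. Its logarithm $L_u=\log u^*$ is therefore a well-defined formal vector field. These fields commute and depend additively and equivariantly on $u$. Extend $L$ linearly to $V\otimes(\mathbb R^n)^*$.

An $\mathrm{SL}_n$-invariant polynomial in $(\xi,w)\in(\mathbb R^n)^*\times\mathbb R^n$ that is linear in $\xi$ is a multiple of $\xi(w)$. An equivariant $\mathbb R^n$-valued one is a multiple of $\xi(w)w$. To see both facts, fix $w\ne0$ and use the subgroup $\mathrm{SL}_{n-1}$ of its stabiliser, noting that $n-1\ge3$. By Zariski density of $\Lambda_3$, we get
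$$L_{v\otimes\xi}=\xi(w)\Big(F_v+b_v\sum_i w_i\partial_{w_i}\Big).$$
Here $F_v$ is a smooth vector field on $Q$ and $b_v$ is a smooth function on $Q$, both linear in $v\in V$.

Take $\xi=w_4$ and restrict this polynomial field to $w=se_4$ with $s>0$. On $\hat Q=Q\times(0,\infty)$ we obtain smooth vector fields
$$Y_v=s(F_v+b_v\mathcal E),\qquad \mathcal E=s\partial_s.$$
Let $\Gamma_3$ act on $\hat Q$ by $g(y,s)=(gy,a_g(y)s)$. Then
$$[Y_v,Y_{v'}]=0,\qquad[\mathcal E,Y_v]=Y_v,\qquad g_*Y_v=Y_{gv},\qquad g_*\mathcal E=\mathcal E. \tag{1}$$
In particular,
$$Dg\,F_v(y)=a_g(y)F_{gv}(gy).\tag{2}$$

At $y\in M_2$, the image of $DE_{34}-1$ is spanned by $F_{e_3}(y)$. Since $E_{34}\in\Lambda_2$, Lemma 3.2(2) gives
$$F_{e_3}\neq0\quad\text{everywhere on }M_2.\tag{3}$$

## 5. The vector fields are independent

We first describe some separating surfaces in $\tilde Q$.

Let $\xi\in\mathbb Zx_2+\mathbb Zx_3$ be primitive. Choose $g\in\Gamma_{23}$ with $g\mathbb R^2=\ker\xi\subset V$, and define the *wall* $W_\xi=g\tilde M_2$. It is independent of $g$ by Lemma 3.2(3). It is a properly embedded plane containing the line $\tilde M_1$, and it is tangent at $o$ to $\ker\xi$. By mod $2$ Alexander duality it has two sides. Label them by the sign of $\xi$ on $T_o\tilde Q=V$, and write $\epsilon_\xi(z)$ for the sign of the side containing $z$. Then $\epsilon_\xi(gz)=\epsilon_{\xi\circ g}(z)$ for $g\in\Gamma_{23}$.

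If $\xi,\eta$ form a basis of $\mathbb Zx_2+\mathbb Zx_3$, then $W_\xi\cap W_\eta=\tilde M_1$. It suffices to check this for the coordinate basis, where the two relevant conjugates of $D_2$ generate $D_1$.

So $W_\xi\cup W_\eta\cup W_{\xi+\eta}$ consists of six half-planes glued along a line. Its group $H^2_c(\,\cdot\,;\mathbb F_2)$ has dimension $5$, so its complement has six components. Six sign patterns already occur near $o$, so no others occur. Thus, away from the walls,
$$\epsilon_\xi(z)=\epsilon_\eta(z)=+\quad\Longrightarrow\quad\epsilon_{\xi+\eta}(z)=+.\tag{4}$$

**Lemma 5.1.** *The function $\sigma=|F_{e_2}|^2+|F_{e_3}|^2$ does not vanish identically on any nonempty compact $\Gamma_{23}$-invariant set $Z\subset\tilde Q$.*

*Proof.* We use a metric lifted from $Q$. By (2), (3), (F3) and compactness of $M_2$,
$$\sigma\ge c|\xi|^{-C}\quad\text{on }W_\xi.\tag{5}$$
Suppose that $\sigma|_Z=0$. Then $Z$ misses every wall. We may assume that $Z$ is a minimal set.

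Let $m$ be the least dimension of a submanifold containing a nonempty relatively open subset of $Z$. Choose an open set $O$ meeting $Z$, and an $m$-dimensional submanifold $A\subset O$ containing $Z\cap O$.

We claim that $\sigma|_A$ vanishes to infinite order at every point of $Z\cap O$. If not, choose a point of $Z\cap O$ where the order of vanishing $r\geq1$ is least. Some partial derivative of order $r-1$ has nonzero differential there and vanishes at all nearby points of $Z$. Its zero set contradicts the choice of $m$.

By minimality, the translates of $O$ cover $Z$, and the claim applies to each translate. Thus $Z$ is covered by finitely many compact embedded $m$-discs on which $\sigma$ vanishes to infinite order at the points of $Z$.

Take $z\in Z$. Some positively oriented basis $\xi,\eta$ has $\epsilon_\xi(z)=\epsilon_\eta(z)=+$. After moving $z$ by $\Gamma_{23}$, we may assume this basis is $x_2,\ x_3-x_2$. Repeated use of (4) gives
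$$\epsilon_{x_2+kx_3}(z)=+\quad(k\ge0),\qquad \epsilon_{x_2+kx_3}(z)=-\quad(k<0).$$
Hence the points $z_k=E_{23}^kz$ and $z_l$, for $k<l$, lie on opposite sides of $W_{x_2-lx_3}$.

For large $q$, two of $z_0,\dots,z_q$ lie in the same disc at coordinate distance at most $Cq^{-1/3}$. The segment joining them in that disc meets a wall $W_{x_2-lx_3}$ with $l\le q$. At the intersection point, (5) gives $\sigma\ge cq^{-C}$. Taylor's theorem gives $\sigma\le C_Nq^{-N}$ for every $N$. This is a contradiction. ∎

**Proposition 5.2.** *The fields $Y_{e_1},Y_{e_2},Y_{e_3}$ are linearly independent everywhere.*

*Proof.* We first show that $F(y):V\to T_yQ$ always has rank at least $2$. Otherwise, the locus where the rank is at most $1$ maps under $h$ to a nonempty closed $\Gamma_3$-invariant subset of $T^3$.

Such a subset contains a rational point. Indeed, if it contains a point with $x_1$ irrational, say, then applying $E_{21},E_{31}$ and then $E_{12}$ shows that it contains $T^2$. After applying an element of $\Gamma_3$, we find $x\in\mathbb Qe_1$ such that the rank is at most $1$ somewhere on $\tilde Q\cap h^{-1}(x)$.

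The stabiliser of $x$ modulo $\mathbb Z^3$ has finite index in $\Gamma_3$. It acts on the compact set of points of $Q$ over $x$ where the rank is at most $1$. Either $F=0$ at one of these points, or $\ker F$ is a continuous equivariant map from this set to the dual projective plane. In the second case the map is onto, by minimality. In both cases
$$\{z\in\tilde Q\cap h^{-1}(x):F_{e_2}(z)=F_{e_3}(z)=0\}$$
is nonempty. It is compact and $\Gamma_{23}$-invariant, which contradicts Lemma 5.1.

Now let $Z\subset Q$ be the compact invariant set over which some $Y_v$ with $v\ne0$ vanishes. On $Z$ the rank of $F$ is exactly $2$. The map $\kappa=\ker F:Z\to\mathbb{RP}^2$ extends smoothly to a neighbourhood, as the lowest eigenline of $F^*F$.

Since the fields commute, their local flows preserve the zero set of each $Y_v$. So at points of $Z$ the derivative $D\kappa$ kills the image of $F$, and has rank at most $1$. By Sard's theorem, $\kappa(Z)$ has measure zero. It is also closed and $\Gamma_3$-invariant, so it is empty. ∎

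## 6. The structure of $Q$

**Proposition 6.1.** *$Q$ is $\Gamma_3$-equivariantly diffeomorphic to a $3$-dimensional model.*

*Proof.* The fields $Y_v$ span a codimension-one foliation of $\hat Q$. It has charts $(u,\tau)\in V\times\mathbb R$ in which $Y_v=\partial_v$. By (1), in such a chart
$$\mathcal E=-(u+\beta(\tau))\cdot\partial_u+e(\tau)\partial_\tau\tag{6}$$
for smooth functions $\beta$ and $e$.

Let $B=\{\det F=0\}\subset Q$. Its preimage $\hat B$ is the set where $\mathcal E$ is tangent to the foliation, namely $\{e=0\}$. So $\hat B$ is a union of leaves.

*Step 1: $B$ is a union of spheres.* On $\hat B$, define $p\in V\setminus0$ by $Y_p=-\mathcal E$. By (6), $Y_vp=v$ and $\mathcal Ep=-p$. Since $B$ is compact, $p:\hat B\to V\setminus0$ is proper. Thus smooth paths in $V\setminus0$ lift to leaves, so $p$ is a covering map on each leaf, and hence a diffeomorphism. Each leaf of $\hat B$ is therefore the preimage of an embedded $2$-sphere in $Q$.

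Such a leaf is simply connected. So for any compact round shell $A\subset V\setminus0$ around the unit sphere, flowing from a transversal gives a chart $A\times(-\varepsilon,\varepsilon)$ with $u=p$ on $\tau=0$. In this chart $\beta(0)=0$ and $e(0)=0$. For small $\varepsilon$, the hypersurface $|u|=1$ projects diffeomorphically to a collar $S^2\times(-\varepsilon,\varepsilon)\subset Q$, which meets $B$ in $S^2\times\{e=0\}$.

Cover $B$ by finitely many compact subcollars whose boundary spheres lie in $B$, allowing a single sphere as a subcollar. Cut $Q$ along these boundary spheres. Each resulting piece is either a product inside a collar or a component of $Q\setminus B$. Each sphere lifts to $\tilde Q$, so it is null-homologous mod $2$ and separates $Q$. The pieces therefore form a finite tree.

In particular, every component $\Omega$ of $Q\setminus B$ has finitely many ends, each a half-collar. All but finitely many components are products $S^2\times\mathbb R$. By Mayer–Vietoris,
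$$V^*=H^1(Q;\mathbb R)\cong\bigoplus_\Omega H^1(\Omega;\mathbb R).\tag{7}$$

*Step 2: the components of $Q\setminus B$.* Over $\Omega$, the leaves project by local diffeomorphisms. This gives $\Omega$ an atlas with transition maps $u\mapsto\lambda u+m$, where $\lambda>0$ and $m\in V$. In these charts, $g\in\Gamma_3$ has the form $u\mapsto\lambda gu+m$.

Consider an end $0<\tau<\varepsilon$ of $\Omega$. A developing map there is the restriction to $|u|=1$ of a function $\psi=\lambda(\tau)u+m(\tau)$ with $\mathcal E\psi=0$. By (6), this condition means
$$e\lambda'=\lambda,\qquad m'=\beta\lambda'.$$
Since $0<|e(\tau)|\le C\tau$, the radius $\lambda$ tends monotonically to $0$ or $\infty$ as $\tau\to0$. We may assume $|\beta|\le\frac12$, so the image spheres are strictly nested. Hence the end develops diffeomorphically onto a punctured neighbourhood of a point of $V\cup\{\infty\}=S^3$. Adding one point at each end gives a closed manifold $\bar\Omega$.

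The logarithm of the dilation holonomy is a class in $H^1(\Omega;\mathbb R)$. If $\Omega$ is not a product, a finite-index subgroup of $\Gamma_3$ preserves $\Omega$ and this class. By (7), $H^1(\Omega;\mathbb R)$ is a quotient of the irreducible module $V^*$, so the class is zero. For products it is zero trivially.

Thus the translation fields $\partial_v$ are globally defined on $\Omega$. They extend smoothly to $\bar\Omega$, where they are complete, and they vanish exactly at the points that develop to $\infty$. The complement of those points is connected, so it is a single orbit $V/L$ with $L$ discrete. All its ends are spherical, so $L$ is zero or a lattice. Hence $\Omega$ is $V$ or a torus, with finitely many points removed.

If a finite-index subgroup preserves $\Omega$, its dilation factors $\lambda$ form a homomorphism to $\mathbb R_{>0}$, which is trivial by (F2). So each of its elements $g$ acts affinely with linear part $g$. In particular, $\Omega$ cannot be $V$ minus two or more points: a finite-index subgroup would fix two of them, and hence a nonzero vector.

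By (7), exactly one component $\Omega_0$ is toral. All other pieces have valence at most $2$ in the tree. So each puncture $x$ of $\Omega_0$ is filled in $Q$ by a compact set $K_x$, which is a chain of products ending in one component isomorphic to $V$. Every other component of $K_x\setminus B$ is $V$ minus a point.

Collapsing each $K_x$ gives an equivariant map $Q\to\bar\Omega_0$. Take the image of $o$ as origin. The lattice $L$ is $\Gamma_3$-invariant, so it is a multiple of $\mathbb Z^3$. We may therefore identify $\Omega_0$ with $T^3\setminus P_3$, with the linear action, for a finite invariant set $P_3$. Each orbit in $P_3$ consists of all points of a given order.

*Step 3: a smooth position function near $K_x$.* Let $\Delta\subset\Gamma_3$ be the stabiliser of $x\in P_3$. Choose charts $\psi$ as follows:

- on a punctured neighbourhood of $x$ in $\Omega_0$, centre the chart at $x$;
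- on each component $V\setminus\{\mathrm{pt}\}$ in $K_x$, centre it at the puncture;
- on the innermost component $V$, centre it at the fixed point of $\Delta$, which exists by (F2).

Over each of these regions, $Y_v\psi=\mu v$ for a positive function $\mu$ that is constant along leaves. Put $p=\psi/\mu$ there. Together with Step 1, this defines $p$ over a neighbourhood of $K_x$, with
$$Y_vp=v,\qquad \mathcal Ep=-p,\qquad p\circ g=gp\quad(g\in\Delta).\tag{8}$$
It is smooth along leaves and away from $\hat B$. We show that it is smooth everywhere.

Let $S\subset B\cap K_x$ be a $\Delta$-invariant sphere. In the shell charts of Step 1, each $g\in\Delta$ has the form
$$g(u,\tau)=(gu+c_g(\tau),f_g(\tau)).$$
The germs $f_g$ are increasing, because $g$ preserves the side of $S$ containing $\Omega_0$. By (F2) and (F5), they are all trivial. In particular, all spheres of $B$ near $S$ are invariant.

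On the plaque at level $\tau$ we have $p=u+k(\tau)$ for some $k(\tau)\in V$, and (8) gives $(g-1)k(\tau)=c_g(\tau)$. Choose $g\in\Delta$ without eigenvalue $1$. This shows that $k$ is smooth, so $p$ is smooth over a neighbourhood of $S$.

The spheres of $B\cap K_x$ form a compact linearly ordered set. The invariant ones form a closed subset containing the outermost sphere, and we have just seen that this subset is open. The immediate successor of an invariant sphere, if it has one, is also invariant. So all the spheres are invariant, and $p$ is smooth. It also follows that $\Delta$ preserves each component of $K_x\setminus B$.

*Step 4: $K_x$ is a core.* Enlarge the punctured neighbourhood of $x$ to $V\setminus0$, obtaining a manifold $K_x^+=K_x\cup(V\setminus0)$. Let $\mathrm{GL}_3^+(\mathbb R)$ act linearly on each copy of $V$ or $V\setminus0$ in it, and through $p/|p|$ on each sphere. This extends the action of $\Delta$ near $K_x$.

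Near $K_x$, the infinitesimal generator associated with a matrix $A$ is the projection of $Y_{Ap}$. By Step 3, this field is smooth and commutes with $\mathcal E$. So the action is smooth.

Let $0$ denote the centre of the innermost component. The map $p/|p|$ gives a smooth equivariant map $K_x^+\setminus0\to S^2$. Let $I$ be its fibre over $e_1$. The stabiliser of the vector $e_1$ fixes $I$ pointwise, so $\mathrm{SO}(3)$ identifies $K_x^+\setminus0$ with $S^2\times I$. Thus $I$ is an open interval, and the scalars $e^t$ define a flow $\theta_t$ on it.

Identify $I$ with $(0,\infty)$ so that the coordinate is the Euclidean norm near both ends. The resulting identification $K_x^+\cong\mathbb R^3_\theta$ is smooth and equivariant, and it equals $j$ on the outer copy of $V\setminus0$. Do this for one point in each orbit of $P_3$, and transport by $\Gamma_3$. ∎

## 7. Extending the conjugacy to $M$

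Let $X$ be the $d$-dimensional model with the orders and flows found in §6. Write $z\mapsto\bar z$ for the collapsing map $X\to T^d$. The *chart at $x\in P$* is a fixed neighbourhood of the core at $x$, viewed in $\mathbb R^d_\theta$. The map $j$ preserves directions and sends $r\partial_r$ to the generator of $\theta$. Hence
$$\text{the inclusion }T^d\setminus P\to X\text{ has derivative at most }C/\operatorname{dist}(\,\cdot\,,P).\tag{9}$$

Let $X_k\subset X$ be the $k$-dimensional model with the same data. It is fixed pointwise by $H_k$. Proposition 6.1 gives a $\Gamma_3$-equivariant diffeomorphism $\phi_3:X_3\to M_3$. For $k=1,2$, the fixed set of $H_k\cap\Gamma_3$ in $X_3$ is $X_k$. So $M_k\subset\phi_3(X_k)$, and equality holds because both are closed connected $k$-manifolds.

### An equivariant map on a dense set

Define $\phi$ on $\Lambda_1X_2$ by
$$\phi(\lambda z)=\lambda\phi_3(z)\qquad(\lambda\in\Lambda_1,\ z\in X_2).$$

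To see that this is well defined, suppose that $z$ and $\lambda z$ both lie in $X_2$. By moving $\lambda e_2$ into $\langle e_2,e_3\rangle$ with $\Lambda_2$, we can write $\lambda=\lambda'g\eta$ with $\lambda'\in\Lambda_2$, $g\in\Gamma_{23}$ and $\eta\in H_2$. Then $gz=\lambda z\in X_2$, and
$$\lambda\phi_3(z)=\lambda'\phi_3(gz)=\phi_3(\lambda z).$$

In the same way, $\Gamma=\Lambda_1\cdot\mathrm{SL}_2(\mathbb Z)\cdot H_1$, with $\mathrm{SL}_2(\mathbb Z)$ acting on the first two coordinates. Hence $\Gamma X_1\subset\Lambda_1X_2$, and $\phi(\gamma y)=\gamma\phi_3(y)$ for $y\in X_1$. So $\phi$ is $\Gamma$-equivariant on $\Gamma X_1$. Put
$$\mathcal A_q=\bigcup_{\|\gamma\|\le q}\gamma X_1 .$$

**Lemma 7.1** (Euclid's algorithm). *Let $n\ge2$, $\rho>0$ and $q\ge1$, and let $w\in\mathbb R^n$ satisfy $|w|_\infty\le q\rho$. There are $s_1,\dots,s_m$ in a fixed finite subset of $\mathrm{SL}_n(\mathbb Z)$, with $m\le nq+1$, such that the products $\lambda_i=s_1\cdots s_i$ satisfy:*

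- *the entries of $\lambda_i$ have absolute value at most $q$;*
- *$|\lambda_i^{-1}w|_\infty\le|w|_\infty$;*
- *all coordinates of $\lambda_m^{-1}w$ except the first have absolute value less than $\rho$.*

*Proof.* After conjugating by signs, we may assume $w\ge0$. While the current vector has two coordinates $w_a\ge w_b\ge\rho$, subtract $w_b$ from $w_a$ and take $s_i=E_{ab}$. Each step lowers the coordinate sum by at least $\rho$. It changes only column $b$ of the nonnegative matrix $\lambda_i$. The new column has entries at most $q$, because $(\lambda_i^{-1}w)_b\ge\rho$. Finish with a signed permutation. ∎

**Lemma 7.2.**

1. *$\mathcal A_q$ is $C/q$-dense in $X$.*
2. *For all small $\delta>0$ and all $z\in X$, there is $\gamma\in\Gamma$ with $\|\gamma\|\le\delta^{-C}$ and $\operatorname{dist}(\gamma z,X_1)\le\delta$.*

*Proof.* (1) By Lemma 7.1, every nonzero integer vector $v$ with $|v|\le cq$ is proportional to some $\gamma e_1$ with $\|\gamma\|\le q$. So $\mathcal A_q$ contains all points of $T^d\setminus P$ of order at most $cq$. This suffices away from the charts at the points of $P$.

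Let $x=n/m\in P$ with $n\in\mathbb Z^d$. If also $v\equiv n\pmod m$, then $\gamma T^1$ passes through $x$. So $\mathcal A_q$ contains the line $\mathbb Rv$ in the chart at $x$. The directions of these lines are $C/q$-dense.

(2) By Lemma 7.1, we may assume that $\bar z$ is within $C\delta^5$ of $T^1$. If $\operatorname{dist}(\bar z,P)\ge\delta^3$, we are done by (9).

Otherwise $z=ru$, with $|u|=1$, in the chart at a point of $P\cap T^1$. If $|u_i|\le\delta$ for all $i>1$, then $z$ is within $C\delta$ of $X_1$. If $|u_i|>\delta$ for some $i>1$, apply $E_{1i}^k$ with $k=\lceil\delta^{-2}\rceil$. The point stays in the chart, since $k\delta^3$ is small, and its direction comes within $C\delta$ of $\pm e_1$. Finally, rescale $\delta$. ∎

### Approximation near $X_1$

There are tubular coordinates $(y,w)\in X_1\times\mathbb R^{d-1}$ near $X_1$ with the following properties:

- $\lambda(y,w)=(y,\lambda w)$ for $\lambda\in\Lambda_1$, whenever $w$ and $\lambda w$ are both small;
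- $w$ is proportional to the last $d-1$ coordinates of the point, in $T^d$ or in the chart at a point of $P\cap T^1$.

To construct them, use linear coordinates on $T^d\setminus P$ and near the centres of the cores. At $y=\pm re_1\in\mathbb R^d_\theta$, use $(y,w)\mapsto n(\pm w)*y$, where $n(w)$ sends $e_1$ to $e_1+w$ and fixes the other basis vectors. On overlaps, these coordinates differ by multiplying $w$ by a positive function of $y$. So they patch after rescaling.

Use the coordinates of Lemma 4.1 near $M_1$. Applying (∗) to $\Gamma_{23}$, we see that $\phi_3$ has Taylor series $(\phi_3(y),a(y)w)$ along $X_1$, where $w\in\langle e_2,e_3\rangle$. Define a smooth map from a neighbourhood of $X_1$ in $X$ to $M$ by the same formula:
$$\Phi(y,w)=(\phi_3(y),a(y)w),\qquad w\in\mathbb R^{d-1}.$$
To infinite order along $X_1$, the map $\Phi$ commutes with each element of $\Lambda_1$ and agrees with $\phi$ on $X_2$.

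**Lemma 7.3.** *For all $N$, all $q\ge1$ and all $z\in\mathcal A_q$ in a fixed neighbourhood of $X_1$,*
$$\operatorname{dist}(\phi z,\Phi z)\le C_N\,q^C\operatorname{dist}(z,X_1)^N.$$

*Proof.* First consider a point $z=(y,w)$ with $w=\rho n$, where $n\in\mathbb Z^{d-1}$ and $|n|_\infty\le q$. Apply Lemma 7.1 in $\Lambda_1$, and put $z_i=(y,\lambda_i^{-1}w)$. Then $z_m\in X_2$. Consider the sequence
$$\Phi z,\quad\lambda_1\Phi z_1,\quad\dots,\quad\lambda_m\Phi z_m,\quad\lambda_m\phi z_m=\phi z.$$
By (F3) and the two infinite-order properties of $\Phi$, consecutive terms are at distance at most $C_Nq^C|w|^N$. There are at most $Cq$ terms, so
$$\operatorname{dist}(\phi z,\Phi z)\le C_Nq^C|w|^N.\tag{10}$$

Now let $z=\gamma y$ with $y\in X_1$ and $\|\gamma\|\le q$. Put $r=\operatorname{dist}(z,X_1)$. We may assume that $r>0$ and $N\ge1$.

If $\operatorname{dist}(\bar y,P)\le c/q$, then $z$ lies on the line $\mathbb R\gamma e_1$ in the chart at a point of $P\cap T^1$. So (10) applies directly.

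Otherwise, choose an integer $q'$ comparable to $q^{C'}r^{-N}$, for a large constant $C'$ independent of $N$. Approximate $y$ within $1/q'$ by a point $y'\in T^1$ of order dividing $q'$, and put $z'=\gamma y'$. By (9) and (F3),
$$\operatorname{dist}(z,z')+\operatorname{dist}(\phi z,\phi z')\le Cr^N.$$
Estimate (10) applies to $z'$, with $q'$ in place of $q$ and with any exponent $N'$. Taking $N'=(C+1)N$ proves the lemma. ∎

### Smoothness

**Proposition 7.4.** *The map $\phi|_{\Gamma X_1}$ extends to a $\Gamma$-equivariant diffeomorphism $X\to M$.*

*Proof.* Embed $M$ in a Euclidean space, and let $\delta$ be small. By Lemma 7.2(2) and (F3), we can cover $X$, with bounded multiplicity, by balls $B_i$ of radius $\delta^C$ with the following property. For each $i$ there is $\gamma_i$, with norm polynomially bounded in $1/\delta$, such that $\gamma_iB_i$ lies within $2\delta$ of $X_1$.

Take a subordinate partition of unity $\chi_i$ whose $C^k$ norms are polynomially bounded in $1/\delta$. Set
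$$\phi_\delta=\sum_i\chi_i\cdot(\gamma_i^{-1}\circ\Phi\circ\gamma_i).$$
By (F3), for every $k$,
$$\|\phi_\delta\|_{C^k}\le C_k\delta^{-C_k}.\tag{11}$$
By equivariance of $\phi$, (F3) and Lemma 7.3, for every $N$,
$$|\phi_\delta-\phi|\le C_Nq^C\delta^N\quad\text{on }\mathcal A_q.\tag{12}$$
Combining (11), (12) and Lemma 7.2(1), we get
$$\|\phi_\delta-\phi_{\delta/2}\|_{C^0}\le C_Nq^C\delta^N+C\delta^{-C}/q .$$
Take $q=\delta^{-N/(2C)}$. Since $N$ is arbitrary, the left side decays faster than every power of $\delta$.

Now use (11) and the interpolation inequality $\|f\|_{C^k}^2\le C_k\|f\|_{C^0}\|f\|_{C^{2k}}$. They show that $\phi_{2^{-i}}$ converges in every $C^k$ norm. By (12), the limit $\bar\phi$ equals $\phi$ on the dense set $\Gamma X_1$. Hence $\bar\phi$ is a smooth equivariant map $X\to M$.

The proof of Lemma 7.2(1) also shows that $\mathrm{SL}_2(\mathbb Z)X_1$ is dense in $X_2$. So $\bar\phi=\phi_3$ on $X_2$. At $y\in X_1$, the kernel of $D\bar\phi$ is a $\Lambda_1$-invariant subspace of $T_yX=\mathbb R\oplus\mathbb R^{d-1}$ that meets $T_yX_2$ trivially. It is therefore zero.

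The critical set of $\bar\phi$ is thus closed, invariant and disjoint from $X_1$. By Lemma 7.2(2) it is empty, so $\bar\phi$ is a covering map. Its image on $\pi_1$ is $\Gamma$-invariant and contains $[M_1]=\pm e_1$, so it is all of $\mathbb Z^d$. Hence $\bar\phi$ is a diffeomorphism. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.** The action preserves orientation because $\Gamma$ is perfect. By [BKKT, Theorem B], a nontrivial action induces on $H_1(M)$ a homomorphism $\Gamma\to\mathrm{SL}_d(\mathbb Z)$ that is an automorphism. After precomposing with its inverse, we are in the setting of §2. Proposition 7.4 gives the conjugacy. ∎

**Proof of Theorem 1.** The implications (3)⇒(2)⇒(1) are clear. Assume (1). For $d\le3$ there are no exotic tori. For $d=5,6$, [BKKT, Corollary C] gives $M\cong T^d\sharp\Sigma$, and $\Theta_5=\Theta_6=0$. For $d\ge7$, Theorem 2 shows that $M$ is diffeomorphic to a model, and hence to $T^d$. ∎

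**Proof of Corollary 3.** Suppose that $P\neq\emptyset$. Then $T^d\setminus P$ and the union of the interiors of the cores are disjoint nonempty invariant open sets. So no orbit is dense. Each core also contains an open copy of $\mathbb R^d$ on which a finite-index subgroup acts linearly. A nontrivial unipotent element has a wandering open set there. By Poincaré recurrence, no volume form is invariant. ∎
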